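\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\renewcommand{\S}{\mathbb S}
\newcommand{\ve}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\no}{\noindent}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Iso-resonance operators in low dimensions and isospectral metrics on the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\no Jacobi operators on $\Z$ with the same resonances arise from one another by reflecting zeros of a polynomial. We find a multidimensional form of this reflection. For every $n\ge2$ it gives non-congruent operators $-\Div a\nabla+b$ on $\R^n$, with real $a-1,b\in C_c^\infty$, which have the same bound states, resonances and scattering phase. For every $n\ge4$ it gives non-isometric compactly supported perturbations of the Euclidean metric with the same resonances. It also gives isospectral metrics on $\S^3$ and on $\S^4$ which are not locally isometric.
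\end{abstract}

\section{Introduction}

Let $P$ be the self-adjoint operator in $L^2(\R^n,w\,dx)$, $n\ge2$, defined by
\begin{equation}\label{P}
Pu=w^{-1}\bigl(-\Div\sigma\nabla u+Vu\bigr).
\end{equation}
The coefficients are real and smooth, the matrix $\sigma$ is symmetric and positive definite, $w>0$, and $\sigma-I$, $w-1$, $V$ have compact support. Two cases are of special interest. The first is
$$
J=-\Div a\nabla+b
$$
with a scalar function $a>0$. It is the multidimensional continuous counterpart of a Jacobi operator with finitely supported $(a_k-1,b_k)_{k\in\Z}$. The second is the Laplacian $-\Delta_g$ of a metric $g$ which is Euclidean outside a compact set. Here $w=\sqrt{\det g}$, $\sigma=wg^{-1}$ and $V=0$.

The spectrum of $P$ consists of $[0,\infty)$ and finitely many negative eigenvalues. The resolvent $R(\lambda)=(P-\lambda^2)^{-1}$, $0<\arg\lambda<\pi$, regarded as an operator from $L^2_{\rm comp}$ to $L^2_{\rm loc}$, continues meromorphically to the logarithmic cover $\Lambda$ of $\C\setminus\{0\}$, see \cite{DZ}. For odd $n$ the continuation is single-valued on $\C$. The poles with $0<\arg\lambda<\pi$ are the bound states, and the other poles are the resonances. The multiplicity of a point $\lambda_0\in\Lambda$ is
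$$
m(\lambda_0)=\rank\oint_{\lambda_0}R(\lambda)\,\lambda\,d\lambda .
$$
If $\lambda>0$ and $\varphi$ is a finite sum of spherical harmonics, then $Pu=\lambda^2u$ has exactly one solution such that
\begin{equation}\label{as}
r^{\frac{n-1}2}u(r\,\cdot)=e^{-i\lambda r}\varphi+e^{i\lambda r}\psi+o(1)\quad\text{in } L^2(\S^{n-1})\quad\text{as } r\to\infty
\end{equation}
for some $\psi$. Let $\psi_0$ be the corresponding coefficient for $-\Delta$. The S-matrix is the unitary operator $S(\lambda)$ in $L^2(\S^{n-1})$ with $S(\lambda)\psi_0=\psi$. The operator $S(\lambda)-I$ is of trace class, and $\arg\det S(\lambda)$ is the scattering phase.

We call two operators \emph{iso-resonant} if they have the same function $m$ on $\Lambda$, that is, the same bound states and resonances with multiplicities. For Jacobi operators on $\Z$, Korotyaev \cite{K1} described all operators iso-resonant to a given one. They are obtained by replacing some zeros of a polynomial $s$, the numerator of the reflection coefficient, by their inverses, in such a way that $|s|$ is unchanged on the continuous spectrum. We show that a similar reflection exists in higher dimensions, and use it to construct:

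\smallskip
\no{\it i) non-congruent iso-resonant operators $J$ in every dimension $n\ge2$,

\no ii) non-isometric iso-resonant metrics on $\R^n$ for every $n\ge4$,

\no iii) isospectral metrics which are not locally isometric on every compact manifold of dimension $\ge3$ with an effective action of the two-dimensional torus, in particular on $\S^3$ and $\S^4$.}

\begin{theorem}\label{T1}
Let $n\ge2$ and $F(x)=(x_1+ix_2)f(|x|)$, where $f\in C_c^\infty(0,\infty)$ is complex-valued and $|F|<1$. Put
$$
a=\frac1{1+\Re F},\qquad b_\pm=\pm a\Im F-\sqrt a\,\Delta\sqrt a,\qquad J_\pm=-\Div a\nabla+b_\pm .
$$
Then $J_+$ and $J_-$ are iso-resonant, and their S-matrices are unitarily equivalent for each $\lambda>0$. If $f$ is not a constant multiple of a real function, then no isometry $\Phi$ of $\R^n$ satisfies both $a\circ\Phi=a$ and $b_+\circ\Phi=b_-$.
\end{theorem}

For a metric $g$ on an $n$-dimensional manifold we put
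\begin{equation}\label{kap}
\varkappa(g)=\sup\Scal_g\quad\text{if } n=3,\qquad\qquad \varkappa(g)=\sup|\Ric_g|\quad\text{if } n\ge4 .
\end{equation}
Metrics with different values of $\varkappa$ are not isometric, even locally.

\begin{theorem}\label{T2}
For every $n\ge4$ there are smooth metrics $g_\pm$ on $\R^n$, Euclidean outside a compact set and as close to the Euclidean metric in $C^0$ as we wish, with the following properties. The operators $-\Delta_{g_\pm}$ are iso-resonant, their S-matrices are unitarily equivalent for each $\lambda>0$, and $\varkappa(g_+)\ne\varkappa(g_-)$.
\end{theorem}

\begin{theorem}\label{T3}
Let $(M,g)$ be a compact connected Riemannian manifold of dimension $n\ge3$ on which the two-dimensional torus acts effectively by isometries. Then every $C^0$-neighborhood of $g$ contains smooth metrics $g_\pm$ such that $-\Delta_{g_+}$ and $-\Delta_{g_-}$ have the same eigenvalues with multiplicities and $\varkappa(g_+)\ne\varkappa(g_-)$. If $M$ has a boundary, this holds for both the Dirichlet and the Neumann condition.

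In particular, $\S^3$ carries two isospectral metrics whose scalar curvatures have different maxima.
\end{theorem}

\no{\bf Remark.} 1) Theorem \ref{T3} also applies to $\S^4$, the lens spaces, $\S^2\times\S^1$, $\C{\rm P}^2$ and the four-dimensional ball. On the three-dimensional torus there are explicit real-analytic pairs which are $C^\infty$-close to a flat metric, see Section 3.

\no 2) In Theorem \ref{T1} the operators $J_\pm$ can be taken arbitrarily close to $-\Delta$ in the $C^\infty$ topology of the coefficients.

\no 3) Let $n$ be odd. The point $\lambda=0$, which $\Lambda$ omits, is not a pole for $-\Delta_{g_\pm}$, nor for $J_\pm$ if $f$ is small. This follows from Hardy's inequality, since the quadratic forms dominate $c\|\nabla u\|^2$.

\no 4) The construction needs $a\not\equiv1$. We do not decide whether non-congruent real compactly supported potentials can be iso-resonant for $-\Delta+V$ when $n\ge2$. Nor does it give metrics on $\R^2$, $\R^3$ or $\S^2$.

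\smallskip
All three theorems come from one principle. Let $M$ be a compact manifold with a smooth action of a torus $T$, or let $M=\R^n$ with a torus $T\subset SO(n)$. Fix a smooth positive $T$-invariant density $d\varrho$, equal to $dx$ outside a compact set if $M=\R^n$. A triple $(\sigma,V,w)$ consists of a positive definite symmetric form $\sigma$ on $T^*M$ and real functions $V$ and $w>0$, all smooth. It defines an operator $P$ in $L^2(w\,d\varrho)$ by the form $\int(\sigma(du,d\ol v)+Vu\ol v)\,d\varrho$. On $\R^n$ we require $P$ to be of the type \eqref{P}.

We regard elements of the Lie algebra $\mathfrak t$ of $T$ as vector fields on $M$, and characters of $T$ as points $\mu$ of a lattice in $\mathfrak t^*$. A function $u$ has \emph{weight} $\mu$ if $Xu=i\mu(X)u$ for all $X\in\mathfrak t$. This identity extends by linearity to $X\in\mathfrak t\otimes\C$.

\smallskip
\no{\bf Definition F.} {\it Two triples $(\sigma_\pm,V_\pm,w_\pm)$ form a flipped pair if
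\begin{equation}\label{flip}
\begin{gathered}
\sigma_\pm=\sigma_0+\Re(F\,X_\pm\otimes X_\pm),\\
V_\pm=V_0+\Re(\gamma_\pm F),\qquad w_\pm=w_0+\Re(\delta_\pm F),
\end{gathered}
\end{equation}
where $\sigma_0,V_0,w_0$ are real and $T$-invariant, the function $F\in C_c^\infty(M)$ has a weight $e\ne0$, and the constants $X_\pm\in\mathfrak t\otimes\C$ and $\gamma_\pm,\delta_\pm\in\C$ satisfy}
$$
X_-=\ol X_+,\qquad\gamma_-=\ol\gamma_+,\qquad\delta_-=\ol\delta_+ .
$$
Note that the constants are conjugated, but $F$ is not.

\begin{proposition}\label{Pr}
Let $P_\pm$ be the operators of a flipped pair.

\no i) If $M$ is compact, then $P_+$ and $P_-$ have the same eigenvalues with multiplicities, for either the Dirichlet or the Neumann condition if $\partial M\neq\emptyset$.

\no ii) If $M=\R^n$, then $P_+$ and $P_-$ are iso-resonant, and $S_+(\lambda)$, $S_-(\lambda)$ are unitarily equivalent for each $\lambda>0$.
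\end{proposition}

\no{\bf Remark.} The idea of the proof is as follows. In the decomposition by weights, the equation $P_\pm u=Eu$ is given by a block Jacobi matrix. Its entry from the weight $\mu$ to the weight $\mu+e$ is a fixed operator times the scalar polynomial
\begin{equation}\label{s}
s_\pm(\mu,E)=\mu(X_\pm)\,(\mu+e)(X_\pm)+\gamma_\pm-\delta_\pm E .
\end{equation}
Passing from $s_+$ to $s_-$ reflects the complex zeros of this polynomial and preserves its modulus for real $\mu,E$. The phases of the off-diagonal entries of a Jacobi matrix can be changed at will by a diagonal unitary operator. Here that operator may depend on $E$, which is harmless because the two spectra are compared at one energy at a time.

\smallskip
The inverse resonance problem is well understood in one dimension. For Schr\"odinger operators see \cite{Z}, \cite{K2}, \cite{K3} and, for recent work, \cite{BG}. For Jacobi operators see \cite{BNW}, \cite{DS}, \cite{K1}. In higher dimensions Christiansen \cite{C1}, \cite{C2} constructed iso-resonant \emph{complex} potentials by adding a function of positive weight, which makes the problem triangular; a related mechanism appears in \cite{GU}. A real perturbation contains both weights $\pm e$, and Proposition \ref{Pr} can be viewed as a self-adjoint substitute for this triangularity.

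The known self-adjoint examples come from isospectral geometry, see the survey \cite{GPS}. Sunada's method \cite{Su} gives iso-resonant surfaces with Euclidean ends and nontrivial topology, see Brooks and Perry \cite{BP}. Gordon and Perry \cite{GP} obtained metrics on $\R^n$ by the method of torus actions. As far as we know, there were no examples with smooth real coefficients on $\R^n$ for $2\le n\le5$.

Isospectral closed manifolds go back to Milnor \cite{M}. In dimensions two and three they were found by Vign\'eras \cite{V} and then by Sunada's method, and all such pairs are locally isometric. Gordon \cite{G1} found the first closed examples which are not locally isometric, and examples with different maxima of the scalar curvature appeared in \cite{GGSWW}. Schueth \cite{S1} lowered the dimension to four, on $\S^2\times\S^1\times\S^1$. Isospectral metrics on spheres are due to Gordon \cite{G2} and Szab\'o \cite{Sz}, and Schueth \cite{S2} reached $\S^5$ and the six-dimensional ball. To our knowledge, Theorem \ref{T3} gives the first isospectral metrics on $\S^3$ and $\S^4$, and the first closed isospectral three-manifolds which are not locally isometric.

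We take the decomposition by weights from the method of Gordon and Schueth. In their method both metrics are $T$-invariant, and on each weight space they are intertwined by a diffeomorphism. Our metrics are not $T$-invariant, and the intertwining operator is a multiplier on the weight lattice which may depend on the energy.

\section{Proof of main Theorems}

We begin with the known relation between the poles of the resolvent and those of the scattering determinant. It holds for general compactly supported self-adjoint perturbations of $-\Delta$; see \cite{PZ}, \cite{N} for odd $n$ and \cite{CH} for even $n$. For $\lambda\in\Lambda$ we write $\ol\lambda=|\lambda|e^{-i\arg\lambda}$.

\begin{theorem}\label{Tm}
Let $P$ be given by \eqref{P}. Then $\det S$ continues meromorphically from $(0,\infty)$ to $\Lambda$, and
\begin{equation}\label{mm}
m(\lambda)-m(\ol\lambda)=\nu(\lambda),\qquad\lambda\in\Lambda,
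\end{equation}
where $\nu(\lambda)$ is the order of the pole of $\det S$ at $\lambda$, a zero being counted as a pole of negative order.
\end{theorem}

\begin{lemma}\label{Lm}
Two operators of the type \eqref{P} are iso-resonant if they have the same negative eigenvalues with multiplicities and the same function $\det S$ on $(0,\infty)$.
\end{lemma}

\begin{proof}
The function $\nu$ is common to both operators. If $0<\arg\lambda<\pi$, then $m(\lambda)$ is the multiplicity of $\lambda^2$ as an eigenvalue. If $\arg\lambda\in\{0,\pi\}$, then $m(\lambda)=0$ by Rellich's theorem and unique continuation. The identity $R(\lambda)^*=R(e^{i\pi}\ol\lambda)$ gives $m(e^{i\pi}\ol\lambda)=m(\lambda)$. Applying \eqref{mm} at the point $e^{-i\pi}\lambda$ we obtain
$$
m(e^{-i\pi}\lambda)=m(\lambda)+\nu(e^{-i\pi}\lambda).
$$
Hence $m$ is determined on all of $\Lambda$ by $\nu$ and by its values for $0\le\arg\lambda\le\pi$.
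\end{proof}

Now consider a flipped pair. For $E\in\R$ and for the subscripts $+,-,0$ put
$$
Q_E^{\pm,0}(u,v)=\int_M\Bigl(\sigma_{\pm,0}(du,d\ol v)+(V_{\pm,0}-Ew_{\pm,0})\,u\ol v\Bigr)d\varrho .
$$
Every $u\in H^1(M)$ is the sum of its components $u_\mu$ of weight $\mu$. If the norm of $H^1(M)$ is defined by an invariant metric, this sum is orthogonal. Therefore any family of numbers $c_\mu$ with $|c_\mu|=1$ defines a unitary operator
\begin{equation}\label{U}
Uu=\sum_\mu c_\mu u_\mu
\end{equation}
in $H^1(M)$, which maps $H_0^1(M)$ onto itself. If $M=\R^n$, the same formula defines $U$ on each ball centered at $0$, and hence on $H^1_{\rm loc}$.

\begin{lemma}\label{LU}
For each $E\in\R$ there is an operator $U$ of the form \eqref{U} such that
\begin{equation}\label{QU}
Q_E^-(Uu,Uv)=Q_E^+(u,v),\qquad u,v\in H^1(M).
\end{equation}
If $M=\R^n$, this also holds for $u\in H^1_{\rm loc}$ and compactly supported $v\in H^1$.
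\end{lemma}

\begin{proof}
By continuity it is enough to consider $u,v$ with finitely many nonzero components. The form $Q_E^0$ is invariant, so $Q_E^0(u_\mu,v_{\mu'})=0$ for $\mu\ne\mu'$. By \eqref{flip}, the difference $Q_E^\pm(u,v)-Q_E^0(u,v)$ equals
\begin{multline*}
\frac12\int F\Bigl(X_\pm u\;X_\pm\ol v+(\gamma_\pm-\delta_\pm E)\,u\ol v\Bigr)d\varrho\\
+\frac12\int\ol F\Bigl(\ol X_\pm u\;\ol X_\pm\ol v+(\ol\gamma_\pm-\ol\delta_\pm E)\,u\ol v\Bigr)d\varrho .
\end{multline*}
For $X\in\mathfrak t\otimes\C$ we have $Xu_\mu\,X\ol{v_{\mu'}}=\mu(X)\mu'(X)\,u_\mu\ol{v_{\mu'}}$. A function of nonzero weight has zero integral. Thus the first integral contains only the terms with $\mu'=\mu+e$, and the second only those with $\mu=\mu'+e$. With $s_\pm(\mu)=s_\pm(\mu,E)$ from \eqref{s} we obtain
\begin{multline}\label{Jac}
Q_E^\pm(u,v)=\sum_\mu Q_E^0(u_\mu,v_\mu)\\
+\frac12\sum_\mu\Bigl(s_\pm(\mu)\int Fu_\mu\ol{v_{\mu+e}}\,d\varrho+\ol{s_\pm(\mu)}\int\ol Fu_{\mu+e}\ol{v_\mu}\,d\varrho\Bigr).
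\end{multline}
Since $\mu,e,E$ are real, $s_-(\mu)=\ol{s_+(\mu)}$. Since $e\ne0$, the weight lattice is a disjoint union of infinite progressions $\mu+\Z e$. Put $c_\mu=1$ at one point of each progression, and define the other values recursively, in both directions, by
$$
\frac{c_{\mu+e}}{c_\mu}=\frac{s_-(\mu)}{s_+(\mu)}\quad\text{if } s_+(\mu)\ne0,\qquad\qquad c_{\mu+e}=c_\mu\quad\text{if } s_+(\mu)=0 .
$$
Then $|c_\mu|=1$ and $c_\mu\ol{c_{\mu+e}}\,s_-(\mu)=s_+(\mu)$ for all $\mu$. Substituting $Uu,Uv$ into \eqref{Jac} gives \eqref{QU}. For the last assertion we argue in the same way on a ball centered at $0$ which contains the support of $v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pr}]
The multiplicity of $E\in\R$ as an eigenvalue of $P_\pm$ is the dimension of the space
$$
\{u\in H:\ Q_E^\pm(u,v)=0\ \text{ for all } v\in H\},
$$
where $H=H^1(M)$, or $H=H_0^1(M)$ for the Dirichlet condition. By Lemma \ref{LU}, $U$ maps one of these spaces onto the other. This proves i), and shows that in case ii) the operators have the same eigenvalues with multiplicities.

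Let $M=\R^n$ and $E=\lambda^2>0$. By Lemma \ref{LU}, $U$ takes solutions of $P_+u=Eu$ to solutions of $P_-u=Eu$. On every sphere $|x|=r$ it acts as one and the same unitary operator $U_0$ in $L^2(\S^{n-1})$, given by \eqref{U}. This operator preserves each space of spherical harmonics. If $u$ satisfies \eqref{as} with the coefficients $\varphi,\psi$, then $Uu$ satisfies \eqref{as} with $U_0\varphi,U_0\psi$. Since $U$ commutes with $\Delta$, the free coefficient which corresponds to $U_0\varphi$ is $U_0\psi_0$. Therefore
\begin{equation}\label{SU}
S_-(\lambda)U_0=U_0S_+(\lambda).
\end{equation}
In particular $\det S_+(\lambda)=\det S_-(\lambda)$ for all $\lambda>0$, and Lemma \ref{Lm} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For any function $v$ we have
$$
-\Div a\nabla(a^{-1/2}v)=-\sqrt a\,\Delta v+(\Delta\sqrt a)\,v,
$$
and hence $\sqrt a\,J_\pm\,a^{-1/2}=a(-\Delta\pm\Im F)$. Multiplication by $\sqrt a$ is a unitary map from $L^2(dx)$ to $L^2(a^{-1}dx)$, and it is the identity outside a compact set. So it changes neither $m$ nor $S$. It transforms $J_\pm$ into the operators of the triples
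$$
(\sigma_\pm,V_\pm,w_\pm)=(I,\ \pm\Im F,\ 1+\Re F).
$$
Let $T$ be the group of rotations of the $(x_1,x_2)$-plane. Then $F$ has weight $1$, and these triples form a flipped pair with $X_\pm=0$, $\gamma_\pm=\mp i$, $\delta_\pm=1$. Proposition \ref{Pr} gives the first assertion.

Suppose that $f\not\equiv0$ and that an isometry $\Phi$ satisfies $a\circ\Phi=a$ and $b_+\circ\Phi=b_-$. Then $\Phi$ preserves $\Re F$ and $\sqrt a\,\Delta\sqrt a$, and changes the sign of $\Im F$. Thus $F\circ\Phi=\ol F$. The function $|F|$ is even and $\Phi$-invariant, so $\Phi$ fixes its barycenter $0$ and is linear. Let $\xi=\Phi(1,0,\dots,0)$ and $c=\xi_1+i\xi_2$. Evaluating $F\circ\Phi=\ol F$ at the points $(r,0,\dots,0)$ gives $cf(r)=\ol{f(r)}$ for all $r>0$. Hence $|c|=1$ and the function $\sqrt c\,f$ is real.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T2} and \ref{T3}]
Let $(M,g)$ be as in Theorem \ref{T3}, or let it be the Euclidean space $\R^n$, $n\ge4$, with the torus $T$ rotating the $(x_1,x_2)$-plane and the $(x_3,x_4)$-plane.

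An effective torus action on a connected manifold is free on a dense open set. Choose a free orbit $O$ in the interior of $M$. Its induced metric is invariant, so $O=\R^2/\Gamma$ with Euclidean coordinates $\theta=(\theta_1,\theta_2)$ and a lattice $\Gamma$, and $T$ acts by translations. After a rotation of the coordinates, the function $e^{i\tau\theta_1}$ is $\Gamma$-periodic for some $\tau>0$.

Choose an orthonormal basis of the normal space at one point of $O$ and move it along $O$ by $T$. The normal exponential map then identifies a neighborhood of $O$ with $O\times\{y\in\R^{n-2}:|y|<r_0\}$, where $T$ acts on the first factor and $g=|d\theta|^2+|dy|^2+O(|y|)$. Using a cutoff in $y$, we obtain for small $r>0$ an invariant metric $g_0$ such that
$$
g_0=|d\theta|^2+|dy|^2\ \text{ on the tube } \{|y|\le r\},\qquad g_0=g\ \text{ outside } \{|y|\le2r\}.
$$
As $r\to0$, it tends to $g$ in $C^0$. Let $d\varrho$ be the volume density of $g_0$.

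Take the metrics $G_\pm$ and the number $L$ from Theorem \ref{Tmod} below, and let $N\in\tau\N$, $N>2L/r$. Define $g_\pm$ to be the metric with the matrix $G_\pm(N\theta,Ny)$ on the tube $\{|y|\le r\}$, and $g_\pm=g_0$ elsewhere. Since $G_\pm$ depends on $\theta$ only through $e^{i\theta_1}$ and is Euclidean for $|y|\ge L$, these metrics are well defined and smooth. They are $C^0$-close to $g$ if $r$ and the number $\eta$ in Theorem \ref{Tmod} are small.

By \eqref{mod}, the triples of $-\Delta_{g_\pm}$ form a flipped pair with
$$
F=\phi(Ny)e^{iN\theta_1},\qquad X_\pm=\ell_{\pm,1}\partial_{\theta_1}+\ell_{\pm,2}\partial_{\theta_2},\qquad\gamma_\pm=0,
$$
and with $\delta_\pm$ from \eqref{mod}. Proposition \ref{Pr} gives all the assertions about spectra, resonances and S-matrices.

On the tube, $\Scal$ and $|\Ric|$ for $g_\pm$ are $N^2$ times the same quantities for $G_\pm$ at the point $(N\theta,Ny)$. Outside the tube they are bounded and do not depend on $N$. Since $\varkappa(G_\pm)>0$, we have $\varkappa(g_\pm)=N^2\varkappa(G_\pm)$ for large $N$. These two numbers are different.
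\end{proof}

\section{Properties of the model metrics}

In this section we construct the metrics used in the last proof. The difficulty is that for a Laplacian the coefficient $w$ is determined by the metric, and both $\sigma$ and $w$ must have the form \eqref{flip}. This is the reason for using perturbations of complex rank one. For $\ell\in\C^n$ we write $\ell\cdot\ell=\sum\ell_j^2$ and $|\ell|^2=\sum|\ell_j|^2$.

\begin{lemma}\label{Ldet}
If $z\in\C$ and $\ell\in\C^n$, then
\begin{equation}\label{det}
\det\bigl(I+\Re(z\,\ell\otimes\ell)\bigr)=1+\Re(z\,\ell\cdot\ell)+\frac{|z|^2}4\bigl(|\ell\cdot\ell|^2-|\ell|^4\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The matrix has the form $I+AB$, where $A$ has the two columns $\frac z2\ell$, $\frac{\ol z}2\ol\ell$ and $B$ has the two rows $\ell$, $\ol\ell$. Its determinant equals the $2\times2$ determinant $\det(I+BA)$, which is \eqref{det}.
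\end{proof}

We also need the standard first variation of the curvature at the Euclidean metric, see \cite[Theorem 1.174]{B}. If $G=I+\ve h+O(\ve^2)$ in the $C^2$ norm, then, uniformly,
$$
\Ric_G=\ve\Ric'(h)+O(\ve^2),\qquad\Scal_G=\ve\Scal'(h)+O(\ve^2),
$$
where $(\Div h)_q=\sum_p\partial_ph_{pq}$ and
\begin{equation}\label{lin}
\begin{aligned}
2\Ric'(h)_{pq}&=-\Delta h_{pq}+\partial_p(\Div h)_q+\partial_q(\Div h)_p-\partial_p\partial_q\Tr h,\\
\Scal'(h)&=\Div\Div h-\Delta\Tr h .
\end{aligned}
\end{equation}

\begin{theorem}\label{Tmod}
Let $n\ge3$ and $\eta>0$. There are smooth metrics $G_\pm$ on $\R^2_\theta\times\R^{n-2}_y$ and a number $L>0$ with the following properties.

\no i) $G_\pm=I$ for $|y|\ge L$, and $\|G_\pm-I\|<\eta$ everywhere.

\no ii) There are real smooth $\sigma_0(y)$, $w_0(y)$, a function $\phi\in C_c^\infty(\{|y|\le L\})$, vectors $\ell_-=\ol\ell_+\in\C^2\times\{0\}$ and numbers $\delta_-=\ol\delta_+$ such that
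\begin{equation}\label{mod}
\begin{aligned}
\sqrt{\det G_\pm}\;G_\pm^{-1}&=\sigma_0(y)+\Re\bigl(\phi(y)e^{i\theta_1}\,\ell_\pm\otimes\ell_\pm\bigr),\\
\sqrt{\det G_\pm}&=w_0(y)+\Re\bigl(\delta_\pm\phi(y)e^{i\theta_1}\bigr).
\end{aligned}
\end{equation}

\no iii) The numbers $\varkappa(G_+)$ and $\varkappa(G_-)$ are positive and different.
\end{theorem}

\begin{proof}
We first construct metrics which are periodic in $y$, depend on a small parameter $\ve>0$ and satisfy \eqref{mod}. We compare their curvatures to first order in $\ve$, and then insert a cutoff. Throughout, $F=f(y)e^{i\theta_1}$ and $h_\pm=\partial_\ve G_\pm|_{\ve=0}$.

\smallskip
\no{\it The case $n=3$.} Let $\ell_+=(1,\sqrt{-1+i},0)$ and $\ell_-=\ol\ell_+$, so that $\delta_\pm:=\ell_\pm\cdot\ell_\pm=\pm i$. Put
\begin{equation}\label{G3}
\sigma_\pm=I+\ve k_\pm,\qquad k_\pm=\Re(F\,\ell_\pm\otimes\ell_\pm),\qquad G_\pm=(\det\sigma_\pm)\,\sigma_\pm^{-1}.
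\end{equation}
In dimension three this gives $\sqrt{\det G_\pm}=\det\sigma_\pm$ and $\sqrt{\det G_\pm}\,G_\pm^{-1}=\sigma_\pm$. By Lemma \ref{Ldet},
$$
\det\sigma_\pm=1+\ve\Re(\delta_\pm F)-\frac{1+\sqrt2}2\,\ve^2|f(y)|^2 .
$$
Thus \eqref{mod} holds with $\phi=\ve f$, for any bounded smooth $f$ and small $\ve$.

We have $h_\pm=(\Tr k_\pm)I-k_\pm$, so \eqref{lin} gives $\Scal'(h_\pm)=-\Delta\Tr k_\pm-\Div\Div k_\pm$. Since $\Tr k_\pm=\Re(\pm iF)$ and $\Div\Div k_\pm=-\Re F$, we obtain
$$
\Scal'(h_\pm)=\Re\Bigl(e^{i\theta_1}\bigl(f\pm i(f-f'')\bigr)\Bigr).
$$
Choose $f(y)=1+(1+i)\cos y$. Then
$$
\begin{aligned}
f+i(f-f'')&=1+i+(-1+3i)\cos y,\\
f-i(f-f'')&=1-i+(3-i)\cos y .
\end{aligned}
$$
The moduli of these expressions are convex functions of $\cos y$, so their maxima are attained at $\cos y=\pm1$. Hence
\begin{equation}\label{max3}
\sup\Scal'(h_+)=4,\qquad\sup\Scal'(h_-)=\sqrt{20}.
\end{equation}

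\no{\it The case $n\ge4$.} Let $\ell_\pm=(1,\pm i,0,\dots,0)$ and $\delta_\pm=0$. For real one-forms $A_1,A_2$ on $\R^{n-2}_y$ put
$$
\begin{aligned}
G_0&=(d\theta_1+\ve A_1)^2+(d\theta_2+\ve A_2)^2+|dy|^2,\\
G_\pm^{-1}&=G_0^{-1}+\ve\Re(F\,\ell_\pm\otimes\ell_\pm).
\end{aligned}
$$
We have $\det G_0=1$, and the vectors $\partial_{\theta_1},\partial_{\theta_2}$ are orthonormal for $G_0$. Applying Lemma \ref{Ldet} in a $G_0$-orthonormal frame which contains them gives $\det G_\pm^{-1}=1-\ve^2|f|^2$. Thus \eqref{mod} holds with
$$
w_0=(1-\ve^2|f|^2)^{-1/2},\qquad\sigma_0=w_0G_0^{-1},\qquad\phi=\ve w_0f,
$$
for any bounded smooth $f,A_1,A_2$ and small $\ve$. For $K>0$ choose
$$
f=\sin y_1+i\sin y_2,\qquad A_1=K\cos y_2\,dy_1,\qquad A_2=K\cos y_1\,dy_2 .
$$
Up to symmetry, the nonzero entries of $h=h_\pm$ are
$$
h_{\theta_1y_1}=K\cos y_2,\qquad h_{\theta_2y_2}=K\cos y_1,\qquad h_{\theta_j\theta_k}=-\Re(F\ell_{\pm,j}\ell_{\pm,k}).
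$$
Hence $\Tr h=0$, $(\Div h)_{y_j}=0$ and $(\Div h)_{\theta_k}=-\Re(iF\ell_{\pm,k})$. Now \eqref{lin} gives
$$
\begin{aligned}
2\Ric'(h_\pm)_{\theta_1y_1}&=K\cos y_2+\sin\theta_1\cos y_1,\\
2\Ric'(h_\pm)_{\theta_2y_2}&=K\cos y_1\mp\sin\theta_1\cos y_2 .
\end{aligned}
$$
Apart from these entries and their transposes, the entries of $\Ric'(h_\pm)$ are bounded and do not depend on $K$. Therefore
$$
4|\Ric'(h_\pm)|^2=2K^2(\cos^2y_1+\cos^2y_2)+4K(1\mp1)\sin\theta_1\cos y_1\cos y_2+\rho_\pm ,
$$
where $0\le\rho_\pm\le C$ and $C$ does not depend on $K$. Fixing $K>C/8$, we obtain
\begin{equation}\label{max4}
0<4\sup|\Ric'(h_+)|^2\le4K^2+C<4K^2+8K\le4\sup|\Ric'(h_-)|^2 .
\end{equation}

\no{\it The cutoff.} Let $\chi\in C_c^\infty(\{|y|<1\})$, $0\le\chi\le1$, and $\chi=1$ for $|y|\le1/2$. In both constructions multiply $f$ by $\chi_L(y)=\chi(y/L)$, and for $n\ge4$ multiply $A_1,A_2$ by $\chi_L$ as well. Then ii) holds, $G_\pm=I$ for $|y|\ge L$, and $h_\pm$ is replaced by $\chi_Lh_\pm$. Since $h_\pm$ is smooth and periodic, \eqref{lin} gives, uniformly,
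$$
\Ric'(\chi_Lh_\pm)=\chi_L\Ric'(h_\pm)+O(1/L),\quad\Scal'(\chi_Lh_\pm)=\chi_L\Scal'(h_\pm)+O(1/L).
$$
For large $L$ the set $\{\chi_L=1\}$ contains a period cell, so the suprema in \eqref{max3} and \eqref{max4} change by $O(1/L)$. Fix $L$ so large that they remain positive and different. Then $\varkappa(G_\pm)=\ve\alpha_\pm+O(\ve^2)$ with positive $\alpha_+\ne\alpha_-$, and i), iii) hold for small $\ve$.
\end{proof}

\no{\bf Example $n=3$.} On the torus $\R^3/(2\pi\Z)^3$ no cutoff is needed. Let $\ell_+=(1,\sqrt{-1+i},0)$, $\ell_-=\ol\ell_+$ and
$$
\sigma_\pm=I+\ve\Re\Bigl(\bigl(1+(1+i)\cos y\bigr)e^{i\theta_1}\,\ell_\pm\otimes\ell_\pm\Bigr),\qquad G_\pm=(\det\sigma_\pm)\,\sigma_\pm^{-1}.
$$
The entries of $G_\pm$ are trigonometric polynomials, and $G_\pm\to I$ as $\ve\to0$. By Proposition \ref{Pr} the two metrics are isospectral for all small $\ve>0$, while \eqref{max3} gives
$$
\max\Scal_{G_+}=4\ve+O(\ve^2),\qquad\max\Scal_{G_-}=\sqrt{20}\,\ve+O(\ve^2).
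$$

\no{\bf Example $n=2$.} Let $(r,\vartheta)$ be polar coordinates, and let $\chi\in C_c^\infty(0,\infty)$ be real and nonzero with $|\chi|<1$. Take $F=\chi(r)e^{i(\vartheta+r)}$ in Theorem \ref{T1}. The equation $J_\pm u=Eu$ is equivalent to
$$
-\Delta v-\sqrt{E^2+1}\;\chi(r)\cos(\vartheta+r\pm\beta)\,v=Ev,\qquad v=\sqrt a\,u,\quad\beta=\arg(E+i).
$$
At each energy the two equations have the same spiral potential, up to a rotation by the angle $2\beta$. This rotation is the operator $U_0$ in \eqref{SU}, so the two scattering amplitudes coincide up to a rotation at every energy. The angle varies with the energy, and no single isometry takes $J_+$ to $J_-$.

\begin{thebibliography}{GGSWW}
\footnotesize

\bibitem[BG]{BG} Yu. Belov, P. Gubkin, Resonances sets of Schr\"odinger operators, arXiv:2602.04828.

\bibitem[B]{B} A. Besse, Einstein manifolds, Springer, Berlin, 1987.

\bibitem[BP]{BP} R. Brooks, P. Perry, Isophasal scattering manifolds in two dimensions, Comm. Math. Phys. 223 (2001), 465--474.

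\bibitem[BNW]{BNW} B. M. Brown, S. Naboko, R. Weikard, The inverse resonance problem for Jacobi operators, Bull. London Math. Soc. 37 (2005), 727--737.

\bibitem[C1]{C1} T. Christiansen, Schr\"odinger operators with complex-valued potentials and no resonances, Duke Math. J. 133 (2006), 313--323.

\bibitem[C2]{C2} T. Christiansen, Isophasal, isopolar, and isospectral Schr\"odinger operators and elementary complex analysis, Amer. J. Math. 130 (2008), 49--58.

\bibitem[CH]{CH} T. Christiansen, P. Hislop, Some remarks on resonances in even-dimensional Euclidean scattering, Trans. Amer. Math. Soc. 368 (2016), 1361--1385.

\bibitem[DS]{DS} D. Damanik, B. Simon, Jost functions and Jost solutions for Jacobi matrices, II. Decay and analyticity, Int. Math. Res. Not. 2006, Art. ID 19396.

\bibitem[DZ]{DZ} S. Dyatlov, M. Zworski, Mathematical theory of scattering resonances, Graduate Studies in Mathematics 200, AMS, Providence, 2019.

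\bibitem[G1]{G1} C. Gordon, Isospectral closed Riemannian manifolds which are not locally isometric, J. Differential Geom. 37 (1993), 639--649.

\bibitem[G2]{G2} C. Gordon, Isospectral deformations of metrics on spheres, Invent. Math. 145 (2001), 317--331.

\bibitem[GGSWW]{GGSWW} C. Gordon, R. Gornet, D. Schueth, D. Webb, E. Wilson, Isospectral deformations of closed Riemannian manifolds with different scalar curvature, Ann. Inst. Fourier 48 (1998), 593--607.

\bibitem[GP]{GP} C. Gordon, P. Perry, Continuous families of isophasal scattering manifolds, preprint, 2002.

\bibitem[GPS]{GPS} C. Gordon, P. Perry, D. Schueth, Isospectral and isoscattering manifolds: a survey of techniques and examples, Contemp. Math. 387 (2005), 157--179.

\bibitem[GU]{GU} V. Guillemin, A. Uribe, Spectral properties of a certain class of complex potentials, Trans. Amer. Math. Soc. 279 (1983), 759--771.

\bibitem[K1]{K1} E. Korotyaev, Inverse resonance scattering for Jacobi operators, Russ. J. Math. Phys. 18 (2011), 427--439.

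\bibitem[K2]{K2} E. Korotyaev, Inverse resonance scattering on the real line, Inverse Problems 21 (2005), 325--341.

\bibitem[K3]{K3} E. Korotyaev, Inverse resonance scattering on the half line, Asymptot. Anal. 37 (2004), 215--226.

\bibitem[M]{M} J. Milnor, Eigenvalues of the Laplace operator on certain manifolds, Proc. Nat. Acad. Sci. USA 51 (1964), 542.

\bibitem[N]{N} L. Nedelec, Multiplicity of resonances in black box scattering, Canad. Math. Bull. 47 (2004), 407--416.

\bibitem[PZ]{PZ} V. Petkov, M. Zworski, Semi-classical estimates on the scattering determinant, Ann. Henri Poincar\'e 2 (2001), 675--711.

\bibitem[S1]{S1} D. Schueth, Isospectral manifolds with different local geometries, J. Reine Angew. Math. 534 (2001), 41--94.

\bibitem[S2]{S2} D. Schueth, Isospectral metrics on five-dimensional spheres, J. Differential Geom. 58 (2001), 87--111.

\bibitem[Su]{Su} T. Sunada, Riemannian coverings and isospectral manifolds, Ann. of Math. 121 (1985), 169--186.

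\bibitem[Sz]{Sz} Z. I. Szab\'o, Isospectral pairs of metrics on balls, spheres, and other manifolds with different local geometries, Ann. of Math. 154 (2001), 437--475.

\bibitem[V]{V} M.-F. Vign\'eras, Vari\'et\'es riemanniennes isospectrales et non isom\'etriques, Ann. of Math. 112 (1980), 21--32.

\bibitem[Z]{Z} M. Zworski, A remark on isopolar potentials, SIAM J. Math. Anal. 32 (2001), 1324--1326.

\end{thebibliography}
\end{document}
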